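\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{propintro}[thmintro]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\WK}{{\mathbf W_K}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Wr}{\mathrm{wr}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\vr}{\mathrm{vr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Trans}{\mathrm{Trans}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}

\begin{document}

\title[A stable correspondence for unipotent representations]{A stable local Langlands correspondence \\ for unipotent representations}
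\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11S37, 20G25}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension $K$ of $\Q_p$, split over an
unramified extension of $K$. We show that the local Langlands correspondence for unipotent
$G$-representations, due to Lusztig and Solleveld, can be normalized so that all tempered
L-packets are stable. The stable characters match under transfer between inner forms, and the
normalized correspondence agrees, after semisimplification, with that of Fargues and Scholze.
This makes the L-parameter of a unipotent representation canonical. The prime $p$ is arbitrary.

The proof rests on Bessel's inequality in the space of elliptic characters. The formula of
Hiraga--Ichino--Ikeda for formal degrees turns this inequality into an equality.
\end{abstract}

\maketitle
\tableofcontents

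\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$, with Weil group $\WK$. Let $\mc G$ be a connected reductive
$K$-group which splits over an unramified extension, and write $G = \mc G(K)$. Extending work of
Lusztig \cite{Lus1,Lus2} on simple adjoint groups, Solleveld \cite[Theorem 1]{Sol1} constructed a
bijection
\begin{equation}\label{eq:LLC}
\Irr_\unip (G) \longrightarrow \Phi_{\nr,e}(G), \qquad \pi = \pi(\phi,\rho) \mapsto (\phi_\pi,\rho_\pi) = (\phi,\rho)
\end{equation}
from the irreducible unipotent representations to the unramified enhanced L-parameters.
This bijection
\begin{enumerate}[(a)]
\item respects direct products;
\item is equivariant for the group $X_\Wr (G)$ of weakly unramified characters;
\item gives the correct central characters;
\item matches tempered representations with bounded parameters;
\item matches essentially square-integrable representations with discrete parameters;
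\item matches supercuspidal representations with cuspidal enhanced parameters;
\item intertwines the two cuspidal support maps;
\item satisfies $I_P^G \pi(\phi,\rho^L) \cong \bigoplus_\rho [\rho^L : \rho]\, \pi (\phi,\rho)$ for
$P = LU$ and bounded $(\phi,\rho^L) \in \Phi_{\nr,e}(L)$;
\item respects the two Langlands classifications.
\end{enumerate}
These properties leave room for twisting $\phi_\pi$ by weakly unramified characters. It was also
left open in \cite{Sol1} whether the L-packets $\Pi_\phi (G)$ are stable. We settle both points.

For a bounded unramified parameter $\phi$ we consider the character
\[
\Theta_\phi^G = \sum\nolimits_{\pi \in \Pi_\phi (G)} \dim (\rho_\pi) \, \Theta_\pi ,
\]
which is zero if $\phi$ is not relevant for $G$. For any $\phi$ we denote by $\lambda(\phi)$ its
infinitesimal character, the $G^\vee$-conjugacy class of
$w \mapsto \phi \big( w, \mr{diag}(|w|^{1/2},|w|^{-1/2}) \big)$. Let $\FS (\pi)$ be the semisimple
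parameter that Fargues and Scholze \cite{FaSc} attach to $\pi$. Finally, let $G^*$ be the
quasi-split inner form of $G$ and let $e(G) = \pm 1$ be the Kottwitz sign.

\begin{thmintro}\label{thm:A} \textup{(see Section \ref{sec:LLC})} \\
After twisting by a suitable weakly unramified character on each Bernstein component, the
bijection \eqref{eq:LLC} has the properties \textup{(a)--(i)} and also the following ones.
\begin{enumerate}[\textup{(}A\textup{)}]
\item $\lambda (\phi_\pi) = \FS (\pi)$ for all $\pi \in \Irr_\unip (G)$. Together with \textup{(d)}
and \textup{(i)}, this determines the map $\pi \mapsto \phi_\pi$ uniquely.
\item For every bounded unramified $\phi$, the distribution $\Theta_\phi^G$ is stable.
\item For such $\phi$ we have $\Theta_\phi^G (\gamma) = e(G) \Theta_\phi^{G^*}(\gamma^*)$ whenever
$\gamma \in G$ and $\gamma^* \in G^*$ are strongly regular and stably conjugate.
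\item Suppose that $G$ is quasi-split with compact centre and that $\phi$ is discrete. Then
$\sum_{\pi \in \Sigma} \dim (\rho_\pi) \Theta_\pi$ is not stable for any nonempty proper subset
$\Sigma$ of $\Pi_\phi (G)$.
\end{enumerate}
For unbounded $\phi$, parts \textup{(B)} and \textup{(C)} hold with each $\pi$ replaced by its
standard representation.
\end{thmintro}

Let us compare this with earlier results. The correspondence \eqref{eq:LLC} has been shown to be
functorial for homomorphisms with commutative kernel and cokernel \cite{Sol2} and to satisfy the
Hiraga--Ichino--Ikeda (HII) conjecture \cite{FOS}. It has also been extended to ramified groups
\cite{Sol3}. Stability is known for particular groups. M\oe glin and Waldspurger \cite{MoWa} proved
it for $SO_{2n+1}$ with $p$ large. Arthur's packets for classical groups \cite{Art3} are stable, and
so are those of Gan and Savin for $G_2$ \cite{Tak}. For general groups, a local proof of the
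stability of unipotent packets is listed as an outstanding question in \cite{ACR}.

Fu \cite{Fu} and Hansen \cite{Han} proved stability theorems for the fibres of the map $\FS$. To
apply these to a given packet one has to know the fibres. The map $\FS$ is known for many classical
groups, see \cite{DHKZ} and the references there. For general groups, Cotner and Feng \cite{Cot,CoFe}
determine its restriction to inertia under mild hypotheses, and the whole parameter for many
non-singular supercuspidals. That does not separate unipotent packets, because their parameters
differ only in the image of Frobenius.

Here is the strategy. Everything takes place in the space of square-integrable class functions on
the elliptic set. Assume that $G$ is quasi-split with compact centre and that $\phi$ is discrete.
Let $\pi_\phi$ be the generic Iwahori-spherical member of $\Pi_\phi (G)$, and let $y_\phi$ be the
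projection of its character to the stable functions. Put
$R_\phi = \pi_0 \big( Z_{G^\vee}(\phi) / Z(G^\vee)^\WK \big)$. The fundamental lemma allows us to
compute the length of $y_\phi$ without knowing the other members of the packet.

\begin{propintro} \textup{(see Proposition \ref{prop:norm})} \\
The functions $y_\phi$ are pairwise orthogonal and $\| y_\phi \|^2 = |R_\phi|^{-1}$.
\end{propintro}

Next we consider the formal degree $d_\pi$ of a square-integrable unipotent representation as a
rational function $d_\pi (t)$ of the size of the residue field. These functions are the
coefficients of an explicit combination $\delta (t)$ of compactly induced Deligne--Lusztig characters.

\begin{propintro} \textup{(see Theorem \ref{thm:DL} and Lemma \ref{lem:delta})} \\
Let $\mc G$ be absolutely simple and adjoint. For all $p$ and all $t > 1$, the function $\delta (t)$
is stable and, up to the Kottwitz sign, the same on all inner forms.
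\end{propintro}

For large $p$ the stability of such sums is due to DeBacker and Reeder \cite{DeRe}, see also
\cite{KaVa}. Our argument is different and works for every $p$.

In Section \ref{sec:fdeg} we expand $\delta (t)$ along the orthogonal system $\{ y_\phi \}$. The HII
formula shows that Bessel's inequality is an equality. This identifies $y_\phi$ with a sum over a
fibre of $\FS$, and it shows that the formal degrees in one fibre are proportional as functions of
$t$. A uniqueness theorem of Reeder, Feng and Opdam then yields the Fargues--Scholze parameters of the
supercuspidal unipotent representations. In Section \ref{sec:comp} we pass to all Bernstein components.

Several ideas are borrowed. That Hecke operators detect stability is the insight of Fu and Hansen,
based on \cite{HKW}. Recognizing a character from its very regular values by a norm estimate is a
method of Chan and Oi \cite{ChOi}. Base change of large prime degree is used in a similar spirit in
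\cite{Cot,CoFe}. The link between formal degrees and the coefficients of stable characters goes back
to Shahidi \cite{Sha}, and Lemma \ref{lem:delta} is a variation on formulas in \cite{Ree1,CiOp}.

The strongest expected statement is that the packets satisfy all endoscopic character identities.
That would imply that $\Theta_\phi^G$ spans the stable virtual characters of its packet, which is the
minimality asked for in \cite{Sol1}. We prove neither of these: (B) and (C) are the identities for the
principal endoscopic datum, and (D) is only a weak form of minimality. We also do not treat ramified
groups or fields of positive characteristic.

\section{Parameters and elliptic characters}\label{sec:prel}

All groups are connected reductive $K$-groups that split over the maximal unramified extension
$K_\nr$. The residue field $k$ has $q$ elements. We write $\rk\, G$ for the $K$-rank, $r$ for the
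absolute rank and $W$ for the absolute Weyl group. We fix an inner twist between $\mc G$ and
$\mc G^*$, and we recall that $e(G) = (-1)^{\rk\, G^* - \rk\, G}$. Parabolic induction is normalized.

\subsection{The unipotent correspondence} \

An enhancement of $\phi$ is an irreducible representation of the group $\mc S_\phi$ from \cite{Sol1}.
As usual we extend the Kottwitz character of $\mc G$ to $Z({G^\vee}_{\mr{sc}})$ and use only
enhancements with that central character. For discrete $\phi$ the group $\mc S_\phi$ is a central
extension of $R_\phi$ by $Z({G^\vee}_{\mr{sc}})$. Hence
\begin{equation}\label{eq:sumsq}
\sum\nolimits_{\pi \in \Pi_\phi (G)} \dim (\rho_\pi)^2 = |R_\phi| \qquad \text{for discrete } \phi .
\end{equation}
A bounded parameter $\phi$ is determined by $\lambda (\phi)$, and the cuspidal support map for enhanced
parameters preserves $\lambda (\phi)$ \cite[\S 7]{AMS}.

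Until Section \ref{sec:LLC}, the notation $(\phi_\pi,\rho_\pi)$ refers to Solleveld's family of
bijections. Besides (a)--(i), it has the following properties, see \cite{Sol2,FOS} and
\cite[Theorem 1]{Sol3}.
\begin{enumerate}
\item[(j)] It is compatible with restriction of scalars.
\item[(k)] Let $\eta : \mc G \to \mc G'$ be the quotient by a central subgroup. Then
\[
\eta^* \pi (\phi',\rho') \cong \bigoplus\nolimits_\rho \mr{Hom}_{\mc S_{\phi'}}(\rho',\rho) \otimes
\pi ({}^L \eta \circ \phi', \rho) ,
\]
with respect to an embedding of $\C [\mc S_{\phi'}]$ in $\C [\mc S_{{}^L \eta \circ \phi'}]$.
\item[(l)] The HII conjecture holds. In particular, let $\sigma$ be a unitary supercuspidal unipotent
representation of a Levi subgroup $L$ of $G$. As a function of the unitary unramified character $u$
of $L$, the Plancherel density at $I_P^G (\sigma \otimes u)$ is a constant times the absolute value
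of the $\gamma$-factor, at $s=0$, of $u \phi_\sigma$ acting on $\mr{Lie}(G^\vee) / \mr{Lie}(L^\vee)$.
\end{enumerate}
The part of (l) about formal degrees is stated in Theorem \ref{thm:HII}.

In the situation of (k), the group $G^\vee$ is generated by $Z(G^\vee)^\circ$ and the image of
$G'^\vee$. So every unramified parameter for $G$ has the form $u \cdot ({}^L \eta \circ \phi')$, with $u$
in the group $X_\nr (G)$ of unramified characters. With (b) and (k) we deduce:
\begin{equation}\label{eq:pull}
\begin{array}{l}
\text{every } \pi \in \Irr_\unip (G) \text{ is a constituent of some } u \otimes \eta^* \pi' , \\
\text{with } u \in X_\nr (G),\ \pi' \in \Irr_\unip (G') \text{ and }
\phi_\pi = u \cdot ({}^L \eta \circ \phi_{\pi'}) .
\end{array}
\end{equation}

\subsection{Elliptic characters} \

Assume that $Z(G)$ is compact. Let $G_\el$ be the set of strongly regular elements with compact
centralizer. For an elliptic maximal torus $\mc T$ of $\mc G^*$, let $J(\mc T,G)$ be the set of
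$K$-embeddings $\mc T \to \mc G$ that are stably conjugate to the inclusion. The set
$J(\mc T,G)/G$ of their $G$-conjugacy classes is a torsor under the finite group
\[
A_{\mc T} = \ker \big( H^1 (K,\mc T) \to H^1 (K,\mc G^*) \big) .
\]
This group is the image of the coroot lattice in $X_*(\mc T)_{\WK} \cong H^1 (K,\mc T)$.
The elliptic inner product of class functions on $G_\el$ is
\begin{equation}\label{eq:ip}
\ip{f}{f'} = \sum_{\mc T} \frac{1}{|W(\mc G^*,\mc T)(K)|} \int_{\mc T(K)} |D(x)|
\sum_{j \in J(\mc T,G)/G} f(j x) \overline{f'(j x)} \, \mr dx .
\end{equation}
Here $\mc T$ runs over the stable classes of elliptic maximal tori, $D$ is the Weyl discriminant and
$\mc T (K)$ has volume 1. Let $L^2 (G_\el)$ be the resulting Hilbert space, and let $E(G)$ be the
subspace spanned by the characters $\Theta_\pi$. We use the following facts \cite{Kaz,Art1,ScSt}.
\begin{itemize}
\item $E(G)$ is dense in $L^2 (G_\el)$ and is spanned by tempered characters.
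\item $\ip{\Theta_\pi}{\Theta_{\pi'}}$ is an integer. It vanishes if $\pi$ and $\pi'$ have different
cuspidal supports.
\item If $\pi$ is square-integrable and $\Theta$ is a tempered virtual character, then
$\ip{\Theta}{\Theta_\pi}$ is the coefficient of $\pi$ in $\Theta$.
\end{itemize}
A class function is stable if it is constant on stable conjugacy classes. By \eqref{eq:ip}, averaging
over $j$ is the orthogonal projection $\st$ onto the stable functions. The same formula identifies the
stable functions on $G_\el$ isometrically with those on $G^*_\el$. We make this identification throughout.

For an elliptic endoscopic datum of $G$ with endoscopic group $H$, we write
\[
\iota (G,H) = |\mr{Out}_G (H)|^{-1} \, \big| Z(H^\vee)^\WK / Z(G^\vee)^\WK \big|^{-1} .
\]

\begin{thm}\label{thm:Arthur} \textup{\cite[Proposition 3.5, Theorems 6.1 and 6.2]{Art2}}
\begin{enumerate}[\textup{(}a\textup{)}]
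\item The projection $\st$ preserves $E(G)$. Every stable element of $E(G)$ is the restriction of a
stable tempered virtual character. Endoscopic transfer sends stable (tempered) virtual characters
to (tempered) virtual characters.
\item A linear combination of square-integrable characters which is stable on $G_\el$ is stable. If
two such stable combinations, for $G$ and for $G^*$, agree on the elliptic sets, then they agree on
all pairs of stably conjugate strongly regular elements.
\item For $x \in E(G)$, let $x^H \in E(H)$ be the stable element with
$\ip{x}{\Trans\, \Theta'} = \ip{x^H}{\Theta'}$ for all stable $\Theta' \in E(H)$. Then
\[
\ip{x}{x'} = \sum\nolimits_H \iota (G,H) \ip{x^H}{x'^H} ,
\]
where the sum runs over the equivalence classes of elliptic endoscopic data. The principal datum
contributes $\ip{\st (x)}{\st (x')}$.
\end{enumerate}
\end{thm}

The hypothesis made in \cite{Art2} is a form of the fundamental lemma, which is now a theorem
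\cite{Ngo,Wal}. In general $H$ has to be replaced by a $z$-extension. That is unnecessary for
unramified data, and the other data will contribute zero.

\subsection{Hecke operators} \

We fix an isomorphism $\overline{\Q}_\ell \cong \C$ for some $\ell \neq p$, and we normalize class field
theory in the same way everywhere. By \cite[Theorem I.9.6]{FaSc}, the map $\FS$ is the usual
correspondence for tori. It is compatible with parabolic induction, products, restriction of scalars,
twists by characters, and pullback along homomorphisms that induce an isomorphism of adjoint groups.
(For weakly unramified twists, pass to a $z$-extension.)

In particular $\FS(\pi)$ depends only on the cuspidal support of $\pi$. So $E(G)$ is the orthogonal
direct sum of the spaces
\[
E(G)_\lambda = \mr{span} \{ \Theta_\pi : \FS (\pi) = \lambda \} .
\]
Now let $\mc G$ be absolutely simple and adjoint, and let $\mc G'$ be the inner twist attached to a class
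$b \in H^1 (K,\mc G) \cong \Irr (Z(G^\vee)^\WK)$. Let $V$ be an irreducible representation of $G^\vee$ on
which $Z(G^\vee)^\WK$ acts by $b$. Take $\gamma \in G_\el$, with centralizer $\mc T$. Every weight
$\nu \in X_* (\mc T)$ of $V$ determines a conjugacy class $\gamma_\nu \subset G'_\el$, namely the
stable conjugate of $\gamma$ whose invariant is the image of $\nu$ in $H^1 (K,\mc T)$. Put
\begin{equation}\label{eq:TV}
(T_V f)(\gamma) = \sum\nolimits_\nu \dim (V_\nu) \, f (\gamma_\nu) \qquad f \in L^2 (G'_\el) .
\end{equation}
By \eqref{eq:ip} this operator has norm at most $\dim V$. On stable functions it is multiplication by
$\dim V$.

\begin{thm}\label{thm:HKW} \textup{\cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW}} \\
Let $\pi'$ be an irreducible $G'$-representation. Then $T_V \Theta_{\pi'}$ is the restriction to $G_\el$
of an integral linear combination of characters $\Theta_\pi$ with $\FS (\pi) = \FS (\pi')$.
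\end{thm}

Up to sign, this combination is the Euler characteristic of a Hecke operator on $\mr{Bun}_G$ applied to
$\pi'$. The claim about parameters holds because Hecke operators commute with excursion operators
\cite[Chapter IX]{FaSc}. The next lemma is essentially contained in \cite{Fu,Han}.

\begin{lem}\label{lem:Hecke}
Let $\mc G$ be absolutely simple and adjoint, and write $\mf g^\vee = \mr{Lie}(G^\vee)$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item A function $f \in L^2 (G_\el)$ is stable if and only if $T_{\mf g^\vee} f = \dim (\mf g^\vee) f$.
\item If $x \in E(G^*)_\lambda$, then $\st (x)$, regarded as a stable function on $G_\el$, lies in
$E(G)_\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) On each stable class, $T_{\mf g^\vee}$ is a convolution operator for the finite abelian group
$A_{\mc T}$. Its eigenvalue on a character $\kappa$ of $A_{\mc T}$ is
$r + \sum_{\alpha} \kappa (\alpha^\vee)$, a sum over all roots. The coroots generate $A_{\mc T}$, so this
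equals $\dim \mf g^\vee$ only for $\kappa = 1$.

(b) Only finitely many eigenvalues occur in (a), so $\st$ is a polynomial in $T_{\mf g^\vee}$. By Theorem
\ref{thm:HKW} it preserves $E(G^*)_\lambda$. Now apply Theorem \ref{thm:HKW} with $\mc G' = \mc G^*$,
and use that $T_V\, \st (x) = \dim (V)\, \st (x)$.
\end{proof}

\section{The stable part of a generic discrete series}\label{sec:generic}

In this section $G$ is quasi-split with compact centre, and we fix a hyperspecial subgroup $G_0$.
Then a parameter is discrete if and only if its centralizer is finite, and discrete parameters are
bounded.

For an unramified semisimple parameter $\lambda$, let $\mr{gen}(\lambda)$ be the Aubert dual of the
irreducible $G_0$-spherical representation with Satake parameter $\lambda$. It is the subquotient of the
unramified principal series for $\lambda$ that is generic for a suitable Whittaker datum. For discrete
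unramified $\phi$, the representation
\[
\pi_\phi := \mr{gen}(\lambda (\phi))
\]
is square-integrable; see \cite{Ree2} for split groups and \cite{Sol4} in general. By (d) and (g) it
belongs to $\Pi_\phi (G)$. Also $\FS (\pi_\phi) = \lambda (\phi)$, by the compatibility of $\FS$ with
parabolic induction. We put
\[
y_\phi = \st (\Theta_{\pi_\phi}) \in E(G) .
\]
For a virtual character $\Theta$, let $m_\lambda (\Theta)$ be the coefficient of $\mr{gen}(\lambda)$ in
$\Theta$.

An endoscopic datum $(H,\mc H,s,\xi)$ is unramified if $\xi (\mc H)$ contains the inertia subgroup of
$\WK \subset {}^L G$. Then $H$ is unramified, and we identify $\mc H$ with ${}^L H$ in such a way that $\xi$ is
the identity on inertia. If the datum is elliptic, then $H$ has compact centre and $\xi$ preserves
boundedness of parameters.

\begin{lem}\label{lem:FL}
Let $\Theta'$ be a stable virtual character for an elliptic endoscopic datum. If the datum is ramified,
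then $m_\lambda (\Trans\, \Theta') = 0$. If it is unramified, then
\[
m_\lambda (\Trans\, \Theta') = \epsilon_H \sum\nolimits_{\lambda' :\, \xi \circ \lambda' = \lambda}
m_{\lambda'}(\Theta') ,
\]
where $\epsilon_H$ has absolute value 1 and depends only on the datum and its transfer factor.
\end{lem}
\begin{proof}
Let $\mc D$ be the Aubert involution on virtual characters. It sends an irreducible character to plus
or minus an irreducible character, and the sign is the same for all Iwahori-spherical representations.
So for $f$ in the spherical Hecke algebra, with Satake transform $\hat f$,
\[
(\mc D \Theta)(f) = \pm \sum\nolimits_\lambda m_\lambda (\Theta) \hat f (\lambda) .
\]
By \cite{Hir}, $\mc D$ preserves stability and commutes with transfer, up to a sign which depends only
on $G$ and $H$. Hence $(\mc D\, \Trans\, \Theta')(f) = \pm (\mc D \Theta')(f^H)$, where $f^H$ is a transfer
of $f$.

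For a ramified datum we can take $f^H = 0$ \cite[Proposition 7.5]{Kot}. For an unramified datum we use
the fundamental lemma for the whole spherical Hecke algebra, which holds for all $p$
\cite{Hal,Ngo,Wal}. It says that, up to the normalization of the transfer factor, we can take $f^H$
spherical with Satake transform $\lambda' \mapsto \hat f (\xi \circ \lambda')$. The lemma follows
because the functionals $f \mapsto \hat f (\lambda)$ are linearly independent.
\end{proof}

\begin{prop}\label{prop:norm}
For discrete unramified parameters $\phi$ and $\psi$, the inner product $\ip{y_\phi}{y_\psi}$ equals
$|R_\phi|^{-1}$ if $\phi$ and $\psi$ are equivalent, and it is zero otherwise.
\end{prop}
\begin{proof}
We use induction on $\dim \mc G$. Put $x = \Theta_{\pi_\phi}$. Consider an elliptic endoscopic datum
and a stable tempered virtual character $\Theta'$ for it. Since $\Trans\, \Theta'$ is tempered,
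\[
\ip{\Trans\, \Theta'}{x} = m_{\lambda (\phi)} (\Trans\, \Theta') .
\]
By Lemma \ref{lem:FL}, $x^H = 0$ if the datum is ramified.

Suppose that it is unramified, that $\xi \circ \lambda' = \lambda (\phi)$ and that
$m_{\lambda'}(\Theta') \neq 0$. Then $\mr{gen}(\lambda')$ is tempered. By (d) and (g) for $H$ we have
$\lambda' = \lambda (\phi')$ with $\phi'$ bounded. The bounded parameters $\xi \circ \phi'$ and $\phi$ have
the same infinitesimal character, so they are equivalent. In particular $\phi'$ is discrete, and
\[
m_{\lambda'}(\Theta') = \ip{\Theta'}{\Theta_{\pi_{\phi'}}} = \ip{\Theta'}{y_{\phi'}} .
\]
With Lemma \ref{lem:FL} we conclude that
\begin{equation}\label{eq:xH}
x^H = \overline{\epsilon_H} \sum\nolimits_{\phi' :\, \xi \circ \phi' \sim \phi} y_{\phi'} .
\end{equation}
For a non-principal datum $\dim H < \dim \mc G$, so the induction hypothesis applies to the $y_{\phi'}$.

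If $\phi$ and $\psi$ are inequivalent, then the sums \eqref{eq:xH} for $\phi$ and $\psi$ have no term in
common. Theorem \ref{thm:Arthur}.c gives
$\ip{y_\phi}{y_\psi} = \ip{\Theta_{\pi_\phi}}{\Theta_{\pi_\psi}} = 0$. For $\phi = \psi$ it gives
\begin{equation}\label{eq:count}
1 = \| y_\phi \|^2 + \sum_{H \text{ non-principal}} \iota (G,H)
\sum_{\phi' :\, \xi \circ \phi' \sim \phi} |R_{\phi'}|^{-1} .
\end{equation}
The double sum is evaluated as in the stabilization of the trace formula. An element
$s \in Z_{G^\vee}(\phi)$ defines a datum with $H^\vee = Z_{G^\vee}(s)^\circ$ and
$\mc H = H^\vee \phi (\WK)$, together with a parameter $\phi'$ for it. This datum is unramified, and it
is elliptic because $Z_{G^\vee}(\phi)$ is finite. We obtain a bijection from the conjugacy classes of
$R_\phi$ to the pairs that consist of an equivalence class of data and an $\mr{Out}_G (H)$-orbit of
parameters $\phi'$ with $\xi \circ \phi' \sim \phi$. The principal datum corresponds to $1 \in R_\phi$.

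The stabilizer of $\phi'$ in $\mr{Out}_G (H)$ is the quotient of $Z_{R_\phi}(s)$ by
$Z_{H^\vee}(\phi') / Z(G^\vee)^\WK$. The latter group has order
$|R_{\phi'}| \, |Z(H^\vee)^\WK / Z(G^\vee)^\WK|$. So the orbit of $\phi'$ has
\[
|R_{\phi'}| \, \iota (G,H)^{-1} \, |Z_{R_\phi}(s)|^{-1}
\]
elements, and it contributes $|Z_{R_\phi}(s)|^{-1}$ to \eqref{eq:count}. The sum of these numbers over all
conjugacy classes of $R_\phi$ is 1. Therefore $\| y_\phi \|^2$ equals the missing term $|R_\phi|^{-1}$.
\end{proof}

\section{Stability of Deligne--Lusztig characters}\label{sec:DL}

In this section $\mc G$ is absolutely simple and adjoint, but not necessarily quasi-split. Let $\mc T$ be an
elliptic maximal torus of $\mc G$ that splits over $K_\nr$. By \cite{DeB}, its apartment over $K_\nr$ meets
the building of $G$ in a single vertex. Let $P$ be the parahoric subgroup at this vertex. It has a
pro-unipotent radical $U$, and $P/U = \overline P (k)$ for a connected reductive $k$-group $\overline P$.
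The group $T = \mc T(K)$ lies in $P$, and $\mc T$ reduces to an elliptic maximal torus $\overline T$ of
$\overline P$.

For a character $\theta$ of $\overline T (k)$, we inflate the Deligne--Lusztig character
$R_{\overline T}(\theta)$ \cite{DeLu} to $P$ and extend it by zero to $G$. For $\gamma \in G_\el$ we put
\[
r_{\mc T,\theta}(\gamma) = \sum\nolimits_{g \in G / P} R_{\overline T}(\theta)(g^{-1} \gamma g) .
\]
The sum is finite, because $\gamma$ fixes only finitely many vertices. For an elliptic $K_\nr$-split maximal
torus $\mc T$ of $\mc G^*$ we define
\[
s^G_{\mc T,\theta} = \sum\nolimits_{j \in J(\mc T,G)/G} r_{j \mc T,\, \theta \circ j^{-1}} .
\]
The number of terms is at most $|H^1 (K,\mc T)| = \det (1 - \Fr \,|\, X_* (\mc T)) \leq 2^r$.

\begin{thm}\label{thm:DL}
If $\gamma \in G_\el$ and $\gamma^* \in G^*_\el$ are stably conjugate, then
$s^G_{\mc T,1}(\gamma) = s^{G^*}_{\mc T,1}(\gamma^*)$. In particular both functions are stable.
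\end{thm}

We first treat large residue fields, and then descend by a congruence.

\subsection{Large residue fields} \

Call $\gamma \in G_\el$ very regular if its centralizer splits over $K_\nr$ and no root takes a value
congruent to 1 on $\gamma$. These elements form a set $G_\vr$ which is a union of stable classes, and
the sets $G_\vr$ for the inner forms correspond to each other.

\begin{lem}\label{lem:vr}
For $\gamma \in G_\vr$ we have $s^G_{\mc T,\theta}(\gamma) = \sum_x \theta (x)$, where $x$ runs over the
elements of $T$ that are stably conjugate to $\gamma$.
\end{lem}
\begin{proof}
The fixed points of $\gamma$ in the building over $K_\nr$ form the apartment of its centralizer
\cite[3.6.1]{Tits}. So $\gamma$ fixes a single point of the building of $G$, and its reduction there is
regular semisimple.

Let $\mc T' \subset \mc G$ be an elliptic $K_\nr$-split maximal torus. On regular semisimple elements,
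$R_{\overline{T'}}(\theta')$ agrees with the character induced from $\theta'$ \cite[Theorem 4.2]{DeLu}.
Two $K_\nr$-split maximal tori with the same reduction are $U$-conjugate \cite[\S 2]{DeB}. It follows that
\begin{equation}\label{eq:vr}
r_{\mc T',\theta'}(\gamma) = \sum\nolimits_{g \in G/T' :\, g^{-1} \gamma g \in T'} \theta' (g^{-1} \gamma g) .
\end{equation}
Hence $s^G_{\mc T,\theta}(\gamma)$ is the sum of $\theta (j^{-1} \gamma)$ over all $j \in J(\mc T,G)$ with
$\gamma \in j(T)$. Since $\gamma$ is strongly regular, $j \mapsto j^{-1} \gamma$ is a bijection from this set
of embeddings to the set of stable conjugates of $\gamma$ in $T$.
\end{proof}

We say that $\theta$ is in general position if its stabilizer in $W(\mc G^*,\mc T)(K)$ is trivial. The
characters which are not in general position lie in a bounded number of subgroups of order
$O(q^{r-1})$. The same holds for the elements of $\overline T (k)$ that are killed by some root. Since
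$|\overline T (k)| \geq (q-1)^r$, both proportions are at most a number $c(q)$ which tends to 0 as
$q \to \infty$. Here and below, all bounds depend only on the absolute root system.

\begin{lem}\label{lem:large}
There is a number $q_0$, depending only on the absolute root system, such that Theorem \ref{thm:DL} holds
whenever $q \geq q_0$.
\end{lem}
\begin{proof}
First let $\theta$ be in general position. Then each term $r_{\mc T',\theta'}$ of $s^G_{\mc T,\theta}$ is, up
to sign, the character of an irreducible supercuspidal representation, compactly induced from $P$
\cite[Lemma 4.5.1]{DeRe}. So it has norm 1. Put $W' = N_G (T') / T'$. By \eqref{eq:vr}, the squared norm
of its restriction to $G_\vr$ is
\[
|W'|^{-1} \int_{T' \cap G_\vr} \Big| \sum\nolimits_{w \in W'} w \theta' \Big|^2 .
\]
Over all of $T'$ the same expression equals 1, because the characters $w \theta'$ are distinct. So the
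displayed number is at least $1 - |W| c(q)$. Therefore the restriction of $s^G_{\mc T,\theta}$ to
$G_\el \setminus G_\vr$ has norm at most $2^r (|W| c(q))^{1/2}$.

Let $\mc G'$ and $V$ be as in \eqref{eq:TV}, and put
\[
v = T_V s^{G'}_{\mc T,\theta} - \dim (V) \, s^G_{\mc T,\theta} .
\]
By Lemma \ref{lem:vr}, $v$ vanishes on $G_\vr$. The operator $T_V$ acts separately on each stable class,
so
\[
\| v \| \leq 2^{r+1} \dim (V) \, (|W| c(q))^{1/2} .
\]
On the other hand, $v$ is an integral combination of irreducible characters by Theorem \ref{thm:HKW}.
Hence $\| v \|^2 \in \Z$, and $v = 0$ for large $q$.

We apply this with $V = \mf g^\vee$, for $G$ and for $G^*$. Lemma \ref{lem:Hecke}.a shows that
$s^G_{\mc T,\theta}$ and $s^{G^*}_{\mc T,\theta}$ are stable. Next we take $\mc G' = \mc G^*$ and $V$ minuscule
or trivial, and we find that the two stable functions agree.

Now fix $\gamma$ and $\gamma^*$, and regard
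\[
F(\theta) = s^G_{\mc T,\theta}(\gamma) - s^{G^*}_{\mc T,\theta}(\gamma^*)
\]
as a function of an arbitrary character $\theta$. The character formula \cite[Theorem 4.2]{DeLu} shows that
$F(\theta) = \sum_{x \in \overline T (k)} a(x) \theta (x)$, with $a$ independent of $\theta$. Moreover $a(x)$
vanishes unless the Teichm\"uller lift of $x$ is geometrically conjugate to the prime-to-$p$ part of
$\gamma$ in its topological Jordan decomposition. Thus $|\mr{supp}\, a| \leq |W|$. We have just seen that
$|\mr{supp}\, F| \leq c(q) |\overline T (k)|$.

If $a \neq 0$, then the uncertainty principle for the finite abelian group $\overline T (k)$ says that
$|\mr{supp}\, a| \, |\mr{supp}\, F| \geq |\overline T (k)|$. This is impossible once $|W| c(q) < 1$. So for
large $q$ we have $F = 0$, and in particular $F(1) = 0$.
\end{proof}

\subsection{Descent to all residue fields} \

Let $K_n / K$ be the unramified extension of degree $n$, with residue field $k_n$. A superscript $(n)$
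indicates an object formed over $K_n$ or $k_n$. The values of $R_{\overline T}(1)$, and hence those of
$s^G_{\mc T,1}$, are integers.

\begin{lem}\label{lem:cong}
Fix $\gamma \in G_\el$. For all sufficiently large primes $n$,
\[
s^{G,(n)}_{\mc T,1}(\gamma) \equiv s^G_{\mc T,1}(\gamma) \pmod n .
\]
\end{lem}
\begin{proof}
Take $n$ prime to the degrees of the splitting fields of $\mc T$ and of $Z_{\mc G}(\gamma)$. Then both tori stay
elliptic over $K_n$. For large $n$, restriction $H^1 (K,\mc T) \to H^1 (K_n,\mc T)$ is an injection between
groups of the same order, and restriction is also injective on $H^1 (K,\mc G)$. So the conjugacy classes of
embeddings of $\mc T$ over $K$ and over $K_n$ correspond bijectively. It therefore suffices to prove the
congruence for $r_{\mc T,1}$, with $\mc T \subset \mc G$.

The group $\mr{Gal}(K_n / K)$, of order $n$, permutes the terms of $r^{(n)}_{\mc T,1}(\gamma)$ and preserves
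their values. By Lang's theorem its fixed points in $\mc G (K_n) / P^{(n)}$ form $G/P$. It remains to show that
\begin{equation}\label{eq:Glaub}
R^{(n)}_{\overline T}(1)(h) \equiv R_{\overline T}(1)(h) \pmod n \qquad \text{for } h \in \overline P (k) ,
\end{equation}
when $n$ is prime to $p\, |\overline P (k)|$. This is a congruence of Glauberman type, compare \cite{Cot}.

Choose a Borel subgroup $B \supset \overline T$ over $\overline k$, and let $X$ be the associated
Deligne--Lusztig variety in the flag variety of $\overline P$. The group
$\mr{Res}_{k_n / k} \overline P$ is geometrically $\overline P^{\, n}$. Let $X'$ be its Deligne--Lusztig variety
for the torus $\mr{Res}_{k_n/k} \overline T$ and the Borel subgroup $B^n$. The two sides of \eqref{eq:Glaub} are
the Lefschetz numbers $\mc L (h,X')$ and $\mc L (h,X)$.

The cyclic permutation $\varsigma$ of the $n$ factors acts on $X'$. It commutes with $h$, and its fixed
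point set is $X$. By \cite[Theorem 3.2]{DeLu} we have $\mc L (h \varsigma, X') = \mc L (h,X)$. Finally,
$\mc L (\cdot, X')$ is a virtual character of $\langle h \rangle \times \langle \varsigma \rangle$ with integer
values, so $\mc L (h \varsigma, X') \equiv \mc L (h,X')$ modulo $n$.
\end{proof}

\emph{Proof of Theorem \ref{thm:DL}.}
For large primes $n$ we have $q^n \geq q_0$, so Lemma \ref{lem:large} applies over $K_n$. By Lemma
\ref{lem:cong}, the integer $s^G_{\mc T,1}(\gamma) - s^{G^*}_{\mc T,1}(\gamma^*)$ is divisible by all large
primes. Hence it is zero. $\qquad \Box$

\section{Formal degrees and Bessel's inequality}\label{sec:fdeg}

We keep the assumption that $\mc G$ is absolutely simple and adjoint. For a facet $\mf f$ of the building,
let $G_{\mf f}$ be its stabilizer and $P_{\mf f}$ the parahoric subgroup, with pro-unipotent radical
$U_{\mf f}$ and reductive quotient $\overline P_{\mf f}$. We use the Haar measure with
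\[
\mr{vol}(P_{\mf f}) = q^{-\dim (\overline P_{\mf f})/2} \, |\overline P_{\mf f}(k)| .
\]
For $\pi \in \Irr_\unip (G)$, the representations $\pi^{U_{\mf f}}$ of $\overline P_{\mf f}(k)$ are unipotent. We
write $\dim_t$ and $\mr{vol}_t$ for generic degrees and volumes, with $q$ replaced by a variable $t > 1$. Put
\begin{equation}\label{eq:EP}
d_\pi (t) = \sum_{\mf f \bmod G} \frac{(-1)^{\dim \mf f} \dim_t (\pi^{U_{\mf f}})}{[G_{\mf f} : P_{\mf f}] \,
\mr{vol}_t (P_{\mf f})} .
\end{equation}
The number $d_\pi (q)$ is the value at 1 of the Euler--Poincar\'e function of $\pi$ \cite[\S III.4]{ScSt}. By
the Plancherel formula, it is the formal degree if $\pi$ is square-integrable, and it is zero for the other
tempered $\pi$.

For square-integrable $\pi$, the function $d_\pi (t)$ is the formal degree as a rational function of $q$, in
the sense of \cite{Ree1,OpSo,Opd}. (There one scales the parameters of the Hecke algebra, which does not
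change the multiplicities in $\pi^{U_{\mf f}}$.) We need two results about these functions.

\begin{thm}\label{thm:HII}
For a discrete unramified parameter $\phi$, let $\gamma_\phi (t)$ be
$|Z_{G^\vee}(\phi)|^{-1} |\gamma (0,\mr{Ad} \circ \phi)|$, normalized according to the above Haar measure and
regarded as a function of $t = q$. It is positive, and it is invariant under $X_\Wr (G)$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item \textup{\cite{Opd,FOS}} For every inner form $G$ and every square-integrable unipotent
$G$-representation $\pi$, we have $d_\pi (t) = \dim (\rho_\pi) \, \gamma_{\phi_\pi}(t)$.
\item \textup{\cite{Ree1,Fen,FeOp}} If $\pi$ is supercuspidal unipotent and $d_\pi (t)$ is a rational
multiple of $\gamma_\phi (t)$, then $\phi \in X_\Wr (G) \phi_\pi$.
\end{enumerate}
\end{thm}

Define a function on $G_\el$ by
\[
\delta^G (t) = (-1)^{\rk\, G} \, t^{r/2} \sum_{\mc T}
\frac{s^G_{\mc T,1}}{|W(\mc G^*,\mc T)(K)| \, \det (t - \Fr \,|\, X_* (\mc T))} ,
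\]
where $\mc T$ runs over the stable classes of elliptic $K_\nr$-split maximal tori of $\mc G^*$.

\begin{lem}\label{lem:delta}
\begin{enumerate}[\textup{(}a\textup{)}]
\item $\delta^G (t)$ is stable and equals $e(G) \delta^{G^*}(t)$.
\item For irreducible $\pi$, the inner product $\ip{\Theta_\pi}{\delta^G (t)}$ equals $d_\pi (t)$ if $\pi$
is unipotent, and it is zero otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is immediate from Theorem \ref{thm:DL}.

(b) Let $\mc T \subset \mc G$ be an elliptic $K_\nr$-split maximal torus, and put
$f = \mr{vol}(P)^{-1} R_{\overline T}(1)$. Then $\mr{tr}\, \pi (f)$ is the multiplicity
\[
m_{\mc T}(\pi) := \ip{\pi^U}{R_{\overline T}(1)}_{\overline P (k)} ,
\]
which is zero unless $\pi$ is unipotent. If $\pi$ is induced from a proper parabolic subgroup, then $\pi^U$ is
a sum of representations that are Harish-Chandra induced from proper Levi subgroups of $\overline P$. As
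$\overline T$ is elliptic, $\mr{tr}\, \pi (f) = 0$ for such $\pi$. By \cite[Theorem A]{Kaz}, the non-elliptic
regular orbital integrals of $f$ vanish. Its elliptic orbital integrals are given by $r_{\mc T,1}$, which
therefore lies in $L^2 (G_\el)$. The Weyl integration formula now shows that
$\ip{\Theta_\pi}{r_{\mc T,1}} = m_{\mc T}(\pi)$.

Write $W_G (\mc T) = N_G (T) / T$. In the definition of $\delta^G (t)$, the conjugacy class of a torus
$\mc T \subset \mc G$ arises from $[W(\mc G,\mc T)(K) : W_G (\mc T)]$ classes of embeddings. So
\begin{equation}\label{eq:tori}
\ip{\Theta_\pi}{\delta^G (t)} = (-1)^{\rk\, G} \, t^{r/2} \sum_{\mc T \bmod G}
\frac{m_{\mc T}(\pi)}{|W_G (\mc T)| \det (t - \Fr \,|\, X_* (\mc T))} .
\end{equation}
It remains to transform \eqref{eq:EP} into \eqref{eq:tori}. The regular character of
$\overline P_{\mf f}(k)$ is a combination of Deligne--Lusztig characters \cite[\S 7]{DeLu}. For a unipotent
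representation $\tau$ of that group, this gives
\[
\frac{\dim_t \tau}{\mr{vol}_t (P_{\mf f})} = (-1)^{\rk\, G} \, t^{r/2} \sum_{\overline T}
\frac{(-1)^{\rk\, \overline T} \ip{\tau}{R_{\overline T}(1)}}{|W_{\overline P_{\mf f}(k)}(\overline T)|
\det (t - \Fr \,|\, X_* (\overline T))} ,
\]
a sum over the conjugacy classes of all maximal $k$-tori of $\overline P_{\mf f}$. We insert this in
\eqref{eq:EP}.

By \cite[\S 2]{DeB}, the $G$-orbits of pairs $(\mf f,\overline T)$ correspond to the $G$-orbits of pairs
$(\mc T,\mf f)$. Here $\mc T$ is a $K_\nr$-split maximal $K$-torus, and $\mf f$ is a facet in its building
$\mc A_{\mc T}$, an affine space of dimension $\rk\, T$. The number
$\ip{\pi^{U_{\mf f}}}{R_{\overline T}(1)}$ does not change when $\mf f$ is replaced by a facet in its closure, by
transitivity of Deligne--Lusztig induction and Harish-Chandra adjunction. So it is constant on
$\mc A_{\mc T}$.

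Let $\Gamma$ be the quotient of $N_G (T)$ by the maximal compact subgroup of $T$. By the orbit-stabilizer
formula, the contribution of $\mc T$ to \eqref{eq:EP} is
\[
(-1)^{\rk\, G + \rk\, T} \, t^{r/2} \, \frac{\ip{\pi^{U_{\mf f}}}{R_{\overline T}(1)}}{\det (t - \Fr \,|\, X_*(\mc T))}
\sum_{\mf f \subset \mc A_{\mc T} \bmod \Gamma} \frac{(-1)^{\dim \mf f}}{|\mr{Stab}_\Gamma (\mf f)|} .
\]
The last sum is the orbifold Euler characteristic of $\mc A_{\mc T} / \Gamma$. If $\rk\, T > 0$ it vanishes,
because a subgroup of finite index in $\Gamma$ acts as a lattice of translations. If $\mc T$ is elliptic it
equals $|W_G (\mc T)|^{-1}$. This proves that \eqref{eq:EP} and \eqref{eq:tori} agree.
\end{proof}

We come to the central argument. For a discrete unramified $\phi$, we regard the function $y_\phi$ for $G^*$ as
a stable function on $G_\el$. Let $X_\phi (G)$ be the set of square-integrable unipotent $G$-representations
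$\pi$ with $\FS (\pi) = \lambda (\phi)$.

\begin{thm}\label{thm:Bessel}
Let $\mc G$ be absolutely simple and adjoint.
\begin{enumerate}[\textup{(}a\textup{)}]
\item Every square-integrable unipotent $G$-representation lies in some $X_\phi (G)$.
\item For all discrete unramified $\phi$ and all $t > 1$, on $G_\el$:
\[
\sum\nolimits_{\pi \in X_\phi (G)} d_\pi (t) \, \Theta_\pi = e(G) \, |R_\phi| \, \gamma_\phi (t) \, y_\phi .
\]
\item If $\pi \in X_\phi (G)$ is supercuspidal, then $\phi \in X_\Wr (G) \phi_\pi$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\delta_2 (t) = \sum_\pi d_\pi (t) \Theta_\pi$, where $\pi$ runs over the finitely many square-integrable
unipotent representations of $G$. By Lemma \ref{lem:delta}.b, this is the orthogonal projection of
$\delta^G (t)$ to the span of all square-integrable characters. Theorem \ref{thm:HII}.a and
\eqref{eq:sumsq} give
\begin{equation}\label{eq:normdelta}
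\| \delta_2 (t) \|^2 = \sum\nolimits_\phi |R_\phi| \, \gamma_\phi (t)^2 .
\end{equation}
Let $n_\phi \geq 1$ be the dimension of the enhancement of $\pi_\phi \in \Pi_\phi (G^*)$. Since $\delta^{G^*}(t)$
is stable,
\begin{equation}\label{eq:coeff}
\ip{\delta^G (t)}{e(G) y_\phi} = \ip{\delta^{G^*}(t)}{y_\phi} = \ip{\delta^{G^*}(t)}{\Theta_{\pi_\phi}}
= n_\phi \gamma_\phi (t) .
\end{equation}
First take $t = q$. Then $\delta^G (q) = \delta_2 (q)$, because the difference is orthogonal to all tempered
characters. By Proposition \ref{prop:norm}, \eqref{eq:coeff} and Bessel's inequality,
\[
\| \delta_2 (q) \|^2 \geq \sum\nolimits_\phi \frac{|\ip{\delta_2 (q)}{y_\phi}|^2}{\| y_\phi \|^2}
= \sum\nolimits_\phi n_\phi^2 \, |R_\phi| \, \gamma_\phi (q)^2 .
\]
Comparing with \eqref{eq:normdelta}, we see that every $n_\phi$ is 1 and that equality holds. Hence the identity
\begin{equation}\label{eq:expand}
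\delta_2 (t) = e(G) \sum\nolimits_\phi |R_\phi| \, \gamma_\phi (t) \, y_\phi
\end{equation}
holds for $t = q$. By Lemma \ref{lem:Hecke}.b, $y_\phi \in E(G)_{\lambda (\phi)}$, and the $\lambda (\phi)$ are
distinct. We project \eqref{eq:expand} to the spaces $E(G)_\lambda$. As all formal degrees are nonzero, this
proves (a), and it proves (b) for $t = q$.

In particular $y_\phi$ lies in the span of the square-integrable characters. So \eqref{eq:coeff} holds with
$\delta_2 (t)$ in place of $\delta^G (t)$, for every $t$. By \eqref{eq:normdelta}, Bessel's inequality for
$\delta_2 (t)$ is again an equality. This gives \eqref{eq:expand}, and then (b), for all $t > 1$.

Square-integrable characters are linearly independent on $G_\el$. So (b) shows that
$d_\pi (t) / \gamma_\phi (t)$ is independent of $t$ for $\pi \in X_\phi (G)$. This constant is rational, for
$d_\pi (t)$ and $\gamma_\phi (t) = d_{\pi_\phi}(t)$ both lie in $t^{r/2} \Q (t)$. Now (c) follows from Theorem
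\ref{thm:HII}.b.
\end{proof}

\section{Comparison of parameters}\label{sec:comp}

From now on $\mc G$ is any connected reductive $K$-group that splits over $K_\nr$.

\begin{lem}\label{lem:general}
Let $\pi \in \Irr_\unip (G)$ be essentially square-integrable. Then $\FS (\pi) = \lambda (\phi)$ for a discrete
unramified $\phi$. If $\pi$ is supercuspidal, then $\FS (\pi) \in X_\Wr (G) \lambda (\phi_\pi)$.
\end{lem}
\begin{proof}
Both $\FS$ and \eqref{eq:LLC} are compatible with unramified twists, pullback from $G_\ad$, products and
restriction of scalars. By \eqref{eq:pull} we may therefore assume that $\mc G$ is absolutely simple and
adjoint. Then we apply Theorem \ref{thm:Bessel}.
\end{proof}

For a supercuspidal representation of a Levi subgroup $L$, Lemma \ref{lem:general} produces a character of
$L$. We have to show that it can be chosen to extend to $G$.

Recall from \cite[\S 3]{Sol1} that the category of unipotent $G$-representations is a product of factors,
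indexed by the conjugacy classes of pairs $(P_{\mf f},\tau)$ with $\tau$ cuspidal unipotent. Each factor is
a single $X_\Wr (G)$-orbit of Bernstein blocks, and the pairs for $G$ and for $G_\ad$ can be identified.
Let $\mf d$ be a $G_\ad$-conjugacy class of such pairs. For a Levi subgroup $M$ of $G$, let
$\Irr (M)_{\mf d}$ be the set of those $\pi \in \Irr_\unip (M)$ whose parabolic induction to $G$ lies in a
factor belonging to $\mf d$.

\begin{prop}\label{prop:blocks}
For every $\mf d$ there exists a $\chi_{\mf d} \in X_\Wr (G_\ad)$ such that
\[
\FS (\pi) = \chi_{\mf d}|_M \cdot \lambda (\phi_\pi)
\]
for all Levi subgroups $M \subset G$, including $M = G$, and all $\pi \in \Irr (M)_{\mf d}$.
\end{prop}
\begin{proof}
By (g) and the compatibility of $\FS$ with parabolic induction, it suffices to treat supercuspidal $\pi$.
By \eqref{eq:pull} for the maps $\mc M \to \mc M / Z(\mc G)$, we may assume that $\mc G$ is adjoint. Both sides
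are equivariant for twists and for $G$-conjugation; for \eqref{eq:LLC} see
\cite[Theorem 4.1 and Proposition 4.2]{Sol1}. So it is enough to fix one Levi subgroup $L$ and one unitary
supercuspidal $\sigma \in \Irr (L)_{\mf d}$, and to find $\chi \in X_\Wr (G)$ with
$\FS (\sigma) = \chi|_L \cdot \lambda (\phi_\sigma)$.

We have $X_\Wr (L) \cong Z(L^\vee)_\Fr$ and $Z(L^\vee) = Z(G^\vee) Z(L^\vee)^\circ$. So Lemma \ref{lem:general}
provides $z \in X_\Wr (G)$ and $x \in X_\nr (L)$ with
\begin{equation}\label{eq:zx}
\FS (\sigma \otimes u) = z|_L \cdot x u \, \lambda (\phi_\sigma) \qquad \text{for all } u \in X_\nr (L) .
\end{equation}
We will show that $\sigma \otimes x \cong \sigma \otimes \chi'|_L$ for some $\chi' \in X_\Wr (G)$. Then
$\chi = z \chi'$ has the required property.

\emph{Step 1: the Hecke algebra.}
By \cite[Proposition 3.2 and \S 3.2--3.3]{Sol1}, the block of $(L,\sigma)$ is equivalent to the module
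category of an affine Hecke algebra, compatibly with parabolic induction. Its root system $R_{\mf f}$ lies in
a lattice $X_{\mf f}$, and $\Irr (X_{\mf f})$ is identified with the set of unramified twists of $\sigma$.
The affine Weyl group is $\Z R_{\mf f} \rtimes W(R_{\mf f})$, and the parameters of all simple affine
reflections are positive powers of $q$ \cite[\S 1.18]{Lus1}. Moreover
\[
X_{\mf f} / \Z R_{\mf f} \cong \Omega_{\mf f} / \Omega_{\mf f,\mr{tor}}
\]
is a subquotient of the abelian group $\Omega = \Irr (X_\Wr (G))$.

So every character of $X_{\mf f} / \Z R_{\mf f}$ comes from some $\chi' \in X_\Wr (G)$ that is trivial on
$\Omega_{\mf f,\mr{tor}}$. Twisting by $\chi'$ preserves the block, and it acts on $\Irr (X_{\mf f})$ as translation
by that character. It therefore suffices to prove that $\alpha (x) = 1$ for every simple root
$\alpha \in R_{\mf f}$.

The root $\alpha$ determines a Levi subgroup $M$ of $G$ in which $L$ is maximal. Let $Y$ be the set of
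$u \in X_\nr (L)$ for which the representation of $M$ induced from $\sigma \otimes u$ has an essentially
square-integrable subquotient. The Hecke algebra for $M$ has semisimple rank one, with parameters
$q_\alpha, q^*_\alpha > 1$. Hence there is a constant $c \in \C^\times$ such that
$Y = \{ u : c\, \alpha (u) \in S \}$, where
\[
S = \big\{ (q_\alpha q_\alpha^*)^{\pm 1/2} \big\} \cup \big\{ -(q_\alpha / q^*_\alpha)^{\pm 1/2} \big\}
\]
and the second set is omitted if $q_\alpha = q_\alpha^*$. The finite set $S$ has a unique element of maximal
absolute value. So $x Y \subset Y$ implies $\alpha (x) = 1$.

\emph{Step 2: if $u \lambda (\phi_\sigma)$ is the infinitesimal character of a discrete parameter $\phi$ for
$M$, then $u \in Y$.}
Write $\mf m^\vee$ and $\mf l^\vee$ for the Lie algebras of $M^\vee$ and $L^\vee$. Let $\Lambda_u$ be the adjoint
action of $u \lambda (\phi_\sigma)(\Fr)$. The $\gamma$-factor of a parameter depends only on its infinitesimal
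character, and $\mf m^\vee / \mf l^\vee$ is the sum of a representation and its dual. So property (l) says that
Harish-Chandra's function $\mu^M (\sigma \otimes u)$ is a nonzero constant times
\begin{equation}\label{eq:mu}
\det \big( 1 - \Lambda_u \,|\, \mf m^\vee / \mf l^\vee \big) \big/
\det \big( 1 - q^{-1} \Lambda_u \,|\, \mf m^\vee / \mf l^\vee \big) .
\end{equation}
This holds at first for unitary $u$, and then as an identity of rational functions.

Decompose $\mf m^\vee$ under $\phi$ into products of unitary unramified characters and irreducible
representations of $SL_2 (\C)$. We see that the multiplicity of the eigenvalue 1 of $\Lambda_u$ on
$\mf m^\vee$ exceeds that of the eigenvalue $q$ by
\[
\dim Z_{M^\vee}(\phi) = \dim Z(M^\vee)^\WK .
\]
The same argument applies to the discrete parameter $u \phi_\sigma$ for $L$. It shows that on $\mf l^\vee$ the
excess is $\dim Z(L^\vee)^\WK = \dim Z(M^\vee)^\WK + 1$. So on $\mf m^\vee / \mf l^\vee$ the eigenvalue $q$ occurs
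once more than the eigenvalue 1.

Each eigenvalue on $\mf m^\vee / \mf l^\vee$ varies as a nontrivial character of the one-dimensional torus
$Z(L^\vee)^{\WK,\circ} / Z(M^\vee)^{\WK,\circ}$. Thus every factor in \eqref{eq:mu} has only simple zeros, and
\eqref{eq:mu} has a pole at $u$. In corank one, a pole of $\mu^M$ gives an essentially square-integrable
subquotient \cite[Corollaire 8.7]{Hei}. Hence $u \in Y$.

\emph{Step 3: $xY \subset Y$.}
Let $u \in Y$, and let $\pi$ be an essentially square-integrable $M$-representation with cuspidal support
$\sigma \otimes u$. By Lemma \ref{lem:general}, $\FS (\pi)$ is the infinitesimal character of a discrete parameter
for $M$. By \eqref{eq:zx} the same holds for $x u \lambda (\phi_\sigma)$, as $z$ is central. Step 2 shows that
$x u \in Y$.
\end{proof}

\section{A stable local Langlands correspondence}\label{sec:LLC}

We choose characters $\chi_{\mf d}$ as in Proposition \ref{prop:blocks} for the $K$-simple factors of
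$\mc G_\ad$, and we take their products. For a Levi subgroup $M$ of $G$ and $\pi \in \Irr (M)_{\mf d}$, we
replace
\begin{equation}\label{eq:new}
(\phi_\pi, \rho_\pi) \qquad \text{by} \qquad
\big( \phi_{\pi \otimes \chi_{\mf d}}, \rho_{\pi \otimes \chi_{\mf d}} \big) = (\chi_{\mf d} \phi_\pi, \rho_\pi) .
\end{equation}
From now on, all notation refers to this normalization.

\begin{thm}\label{thm:new}
The assignment \eqref{eq:new} is a bijection $\Irr_\unip (G) \to \Phi_{\nr,e}(G)$. It has the properties
\textup{(a)--(i)} and \textup{(A)}, and it satisfies \textup{(k)} for $\mc G \to \mc G_\ad$.
\end{thm}
\begin{proof}
We have composed the old bijection with the permutation $\pi \mapsto \pi \otimes \chi_{\mf d}$ of each set
$\Irr (M)_{\mf d}$. The character $\chi_{\mf d}$ has finite order, is trivial on $Z(G)$ and comes from $G_\ad$. So
these permutations preserve temperedness, essential square-integrability, supercuspidality and the
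restriction to $Z(G)$. They commute with weakly unramified twists, parabolic induction, cuspidal supports,
the Langlands classification and pullback from $G_\ad$. By our choice they respect products. Hence (a)--(i)
and (k) persist.

Proposition \ref{prop:blocks} says that now $\lambda (\phi_\pi) = \FS (\pi)$, for $G$ and for its Levi subgroups.
For tempered $\pi$ this determines the bounded parameter $\phi_\pi$. Property (i) then determines $\phi_\pi$
for all $\pi$.
\end{proof}

The packets are thus independent of all choices, and \eqref{eq:new} does not change the numbers
$\dim (\rho_\pi)$. In particular, for a Levi subgroup $M$ the character $\Theta^M_\phi$ is the same whether we
normalize via $G$ or via $M$ itself. By (A) and (j), these characters are also compatible with restriction
of scalars.

\begin{lem}\label{lem:disc}
Parts \textup{(B)} and \textup{(C)} of Theorem \ref{thm:A} hold for discrete $\phi$.
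\end{lem}
\begin{proof}
Suppose first that $\mc G$ is absolutely simple and adjoint. By (A), (d) and (e) we have
$\Pi_\phi (G) = X_\phi (G)$. Theorem \ref{thm:HII}.a is not affected by \eqref{eq:new}. So Theorem
\ref{thm:Bessel}.b becomes
\[
\Theta_\phi^G = e(G) \, |R_\phi| \, y_\phi \qquad \text{on } G_\el .
\]
This holds for $G^*$ as well. Theorem \ref{thm:Arthur}.b now gives (B) and (C). Taking restrictions of scalars
and products, we obtain them for all adjoint groups.

In general, let $\eta : \mc G \to \mc G_\ad$ be the quotient map and write
$\phi = u \cdot ({}^L \eta \circ \phi')$, with $u \in X_\nr (G)$ and $\phi'$ discrete. For every relevant
enhancement $\rho$ of $\phi$,
\[
\sum\nolimits_{\rho'} \dim (\rho') \dim \mr{Hom}_{\mc S_{\phi'}}(\rho',\rho) = \dim \rho .
\]
So (k) and (b) show that $\Theta_\phi^G = u \cdot (\Theta_{\phi'}^{G_\ad} \circ \eta)$, and likewise for $G^*$.
The map $\eta$ preserves stable conjugacy, $u$ takes the same value on stably conjugate elements, and
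$e(G) = e(G_\ad)$. Thus (B) and (C) carry over from $G_\ad$ to $G$.
\end{proof}

\begin{lem}\label{lem:temp}
Parts \textup{(B)} and \textup{(C)} of Theorem \ref{thm:A} hold for all bounded $\phi$. With standard
representations they hold for all unramified $\phi$.
\end{lem}
\begin{proof}
Let $\phi$ be bounded. It comes from a discrete parameter for a Levi subgroup $M^*$ of $G^*$. Suppose that
$\phi$ is relevant for $G$, so that $M^*$ corresponds to a Levi subgroup $M$ of $G$. We multiply the formula in
(h) by $\dim (\rho^M)$ and sum over $\rho^M$, which gives
\[
\Theta^G_\phi = I_P^G \Theta^M_\phi \qquad \text{and} \qquad \Theta_\phi^{G^*} = I_{P^*}^{G^*} \Theta_\phi^{M^*} .
\]
By the formula for induced characters, parabolic induction preserves stability and commutes with transfer
between inner forms. Since $e(M) = e(G)$, the claims follow from Lemma \ref{lem:disc}.

If $\phi$ is not relevant for $G$, then no strongly regular element of $G$ is stably conjugate to an element
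of $M^*$. In that case both sides of (C) vanish.

For unbounded $\phi$, property (i) shows that the weighted sum of standard characters is induced from an
unramified twist of some $\Theta^Q_{\phi_b}$, with $Q$ a Levi subgroup and $\phi_b$ bounded. So the same
argument applies.
\end{proof}

\begin{lem}\label{lem:min}
Suppose that $G$ is quasi-split with compact centre and that $\phi$ is discrete. Then
$\st (\Theta_{\pi_\phi}) = |R_\phi|^{-1} \Theta_\phi^G$ on $G_\el$, and part \textup{(D)} of Theorem \ref{thm:A}
holds.
\end{lem}
\begin{proof}
By (A), $\pi_\phi$ still lies in $\Pi_\phi (G)$. Since $\Theta^G_\phi$ is stable,
\[
\ip{\Theta_\phi^G}{y_\phi} = \ip{\Theta_\phi^G}{\Theta_{\pi_\phi}} = \dim (\rho_{\pi_\phi}) \geq 1 .
\]
On the other hand $\| \Theta_\phi^G \|^2 = |R_\phi|$ by \eqref{eq:sumsq}, and $\| y_\phi \|^2 = |R_\phi|^{-1}$ by
Proposition \ref{prop:norm}. So the Cauchy--Schwarz inequality is an equality, and
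$y_\phi = |R_\phi|^{-1} \Theta_\phi^G$.

Suppose that $\Theta = \sum_{\pi \in \Sigma} \dim (\rho_\pi) \Theta_\pi$ is stable, for some
$\Sigma \subset \Pi_\phi (G)$. Then
\[
|R_\phi|^{-1} \sum\nolimits_{\pi \in \Sigma} \dim (\rho_\pi)^2 = \ip{\Theta}{y_\phi} =
\ip{\Theta}{\Theta_{\pi_\phi}}
\]
is an integer. By \eqref{eq:sumsq}, $\Sigma$ is empty or equal to $\Pi_\phi (G)$.
\end{proof}

Theorem \ref{thm:new} and Lemmas \ref{lem:disc}--\ref{lem:min} together prove Theorem \ref{thm:A}.

\end{document}
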